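# Nahm pole solutions to the SU(2) Kapustin-Witten equations and the Euler characteristic of a ℤ/2 harmonic 1-form

Claude

*Autonomous unpublished manuscript*

ABSTRACT: Taubes proved that a divergent sequence of Nahm pole solutions to the Kapustin-Witten equations on $(0,\infty)\times Y$ has, after renormalization, a weak $\mathbb Z/2$ harmonic 1-form on $Y$ as a limit. This paper proves that such a limit obeys a topological constraint, whatever the metric: the leaves of its kernel have non-negative average Euler characteristic. The constraint comes from a sharp lower bound for the Chern-Simons function. If $Y$ is irreducible and atoroidal, it excludes every ordinary harmonic 1-form and every harmonic map to a simplicial tree. It also gives compactness for a non-empty open set of metrics on every such $Y$.

## 1. Divergent sequences of Nahm pole solutions

Let $Y$ be a closed, connected, oriented Riemannian 3-manifold, and let $t$ be the coordinate on $(0,\infty)$. The unknowns are a connection $A$ on a principal SU(2) bundle $P$ over $(0,\infty)\times Y$ and an $\mathrm{ad}(P)$-valued 1-form $a$ with no $dt$ component. Write the curvature as $dt\wedge E+*B$, and put $C=*(a\wedge a)$. The Kapustin-Witten equations [KW] are

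$$\nabla_t a=B-C,\qquad E=*d_Aa,\qquad d_A{*a}=0.\tag{1.1}$$

Identify $\mathfrak{su}(2)$ with $\mathbb R^3$ so that the bracket is the cross product. At each point $a$ is then a $3\times3$ matrix, and $C$ is its cofactor matrix $\operatorname{cof}a$.

Witten [W] proposed to define invariants by counting the solutions that have a Nahm pole at $t=0$. A count needs a compactness theorem. Taubes [T] showed that compactness on bounded intervals of $t$ can fail only through convergence to a weak $\mathbb Z/2$ harmonic 1-form. He excluded this when the Ricci curvature is positive, where there are no such forms. But these forms are common. They exist for every metric if $Y$ is reducible or Haken [HWZ], and for some metric on every $Y$ [CH]. The question is therefore which of them can be limits. This paper gives a necessary condition.

### a) The asymptotic constraints

**Definition 1.1**: *A* pole solution *is a solution to (1.1) on $(0,2]\times Y$ with the following property. There is an identification of $\mathrm{ad}(P)$ with $TY$ in which $A=\Gamma+b$, where $\Gamma$ is the Levi-Civita connection and $b$ has no $dt$ component, and in which $b$, $a-t^{-1}\mathbb 1$ and their first derivatives along $Y$ are $O(t^{3/4})$.*

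Two quantities are associated to a pole solution:

$$\mathfrak{cs}(t)=\int_{\{t\}\times Y}\big(\langle a,B\rangle-\det a\big),\qquad K=\Big(\int_{\{1\}\times Y}|a|^2\Big)^{1/2}.\tag{1.2}$$

The function $\mathfrak{cs}$ is non-decreasing. A *Nahm pole solution* is a pole solution that extends to $(0,\infty)\times Y$ with $\mathfrak{cs}_\infty=\lim_{t\to\infty}\mathfrak{cs}(t)$ finite. These are the solutions studied in [T]. The definition there implies the asymptotics above by the appendix of [T], the regularity theorem of [MW] and the expansions in [He].

The following part of Theorem A in [T] is used for Theorem C below. Suppose that $K$ and $\mathfrak{cs}_\infty$ are bounded from above along a sequence of Nahm pole solutions. Then, after bundle automorphisms, a subsequence converges to a Nahm pole solution. The convergence is smooth on compact subsets of $(0,\infty)\times Y$, and the differences tend to zero in $W^{1,2}$ on $(0,1]\times Y$. Such a subsequence is called *convergent* here.

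### b) The Euler characteristic of a ℤ/2 harmonic 1-form

Let $\mathcal W$ be the set of sections $w$ of $T^*Y/\{\pm1\}$ for which the tensor $w\otimes w/|w|$ is of class $W^{1,2}$. The norms $|\nabla w|$, $|dw|$ and $|d{*w}|$ are defined almost everywhere. They are taken to be zero where $w=0$.

**Definition 1.2**: *A* $\mathbb Z/2$ harmonic 1-form *is a non-zero, continuous $\nu\in\mathcal W$ which, away from its zero set $Z$, is locally given by a smooth, closed and coclosed 1-form. With $R$ the scalar curvature, its* Euler characteristic *is*

$$\chi(\nu)=\frac1{4\pi}\int_{Y-Z}\Big(\frac{|\nabla\nu|^2}{|\nu|}+R|\nu|\Big).\tag{1.3}$$

The kernel of $\nu$ foliates $Y-Z$, and $\nu$ is a transverse measure for this foliation. Lemma 4.3 shows that (1.3) is finite, and that $2\pi\chi(\nu)$ is the total Gauss curvature of the leaves. If the leaves are compact, then $\chi(\nu)$ is the integral of their Euler characteristics against the transverse measure. For harmonic maps to the circle this is Stern's formula [St].

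### c) The theorems

**Theorem A**: *Let $\{(A_n,a_n)\}$ be a sequence of pole solutions with $K_n\to\infty$ and with $\mathfrak{cs}_n(2)/K_n$ bounded from above. There are a subsequence and a $\mathbb Z/2$ harmonic 1-form $\nu$ with $L^2$ norm 1 such that, for every $t\in(0,2]$:*

- *The tensors $K_n^{-2}\langle a_n\otimes a_n\rangle$ on $\{t\}\times Y$ converge to $\nu\otimes\nu$ in $L^1$.*
- $\displaystyle\liminf_{n\to\infty}\frac{\mathfrak{cs}_n(t)}{K_n}\ \ge\ -2\pi\,\chi(\nu).$

*In particular, if these are Nahm pole solutions and $\mathfrak{cs}_\infty$ is bounded from above along the sequence, then $\chi(\nu)\ge0$.*

Nothing is assumed about the metric, the set $Z$ or the curvatures of the connections.

The inequality is sharp for each sign of $\chi(\nu)$. Let $Y=S^1\times\Sigma$ with $\Sigma$ of constant curvature. Take $A=\Gamma$ and $a=\operatorname{diag}(\lambda,\mu,\mu)$, where $\lambda$ and $\mu$ depend only on $t$ and the first entry is the circle direction. The equations become $\dot\lambda=-\frac12R-\mu^2$ and $\dot\mu=-\lambda\mu$. For large $k$, the solution with a pole at $0$ and $\lambda^2=\mu^2+R\log\mu+k^2$ exists on $(0,2]$. At any fixed $t$, it has $\lambda=k+O(1)$ and exponentially small $\mu$ as $k\to\infty$. Since $\mathfrak{cs}=-\lambda(\frac12R+\mu^2)\operatorname{Vol}(Y)$, equality holds in Theorem A.

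In what follows, *atoroidal* means that $Y$ has no embedded incompressible torus.

**Theorem B**: *Let $Y$ be irreducible and atoroidal, with any metric. Suppose that $\nu$ is a $\mathbb Z/2$ harmonic 1-form of one of these types:*

- *An ordinary harmonic 1-form.*
- *The differential of an equivariant harmonic map from the universal cover of $Y$ to a simplicial metric tree on which $\pi_1(Y)$ acts with finite quotient.*

*Then $\chi(\nu)<0$. So $\nu$ is not the renormalized limit of any sequence of Nahm pole solutions with $K\to\infty$ and $\mathfrak{cs}_\infty$ bounded from above. In the first case, $-\chi(\nu)$ is at least the Thurston norm of the class of $\nu$.*

These are the forms that topology supplies for every metric: the first by Hodge theory, and the second by the tree dual to an incompressible surface (see [HWZ]).

Call a metric *admissible* if each of its $\mathbb Z/2$ harmonic 1-forms has $\chi<0$.

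**Theorem C**: *The admissible metrics form an open set in the $C^\infty$ topology. This set contains all hyperbolic metrics and all metrics with positive Ricci curvature, and it is non-empty whenever $Y$ is irreducible and atoroidal. For an admissible metric:*

- *There exists $\kappa$ such that every pole solution obeys $K\le\kappa\,(1+\max(\mathfrak{cs}(2),0))$.*
- *Every sequence of Nahm pole solutions with $\mathfrak{cs}_\infty$ bounded from above has a convergent subsequence.*
- *Consider the solutions for which $A+ia$ converges smoothly, modulo automorphisms, to a flat connection as $t\to\infty$. Every sequence of these has a convergent subsequence, and their instanton numbers $\int_{(0,\infty)\times Y}\langle E,B\rangle$ are uniformly bounded.*

The restriction on $Y$ is natural. The example above gives divergent sequences with $\mathfrak{cs}_\infty=0$ on the 3-torus, and the Hitchin section gives them on $S^1\times\Sigma$ in higher genus [HM].

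### d) The remainder of this article

The idea behind Theorem A is as follows. Where $t$ is of order $1/K$, the solution is close to a family of solutions of Nahm's equations with parameter $\nu$. On an interval of rescaled length $L$, the $L^2$ metric of this family is asymptotic to $L-1/|\nu|$ times the flat metric. The part proportional to $L$ cancels against the Ricci curvature. The correction $1/|\nu|$ produces (1.3). The main difficulty is to show that no amount of order $K$ is lost at larger $t$, given that nothing is known about $Z$ or about the concentration of curvature. A pair of pointwise inequalities in Section 3 does this.

2. Fundamental identities and first bounds
3. The function $\mathfrak{cs}$ beyond the boundary layer
4. $\mathbb Z/2$ harmonic 1-forms
5. The boundary layer
6. Proofs of Theorems A, B and C

### e) Looking ahead

Several things are not proved here. It is not shown that a form with $\chi\ge0$ is a limit, nor that every metric on an irreducible, atoroidal manifold is admissible. Theorem B does not cover non-simplicial $\mathbb R$-trees. Knots are not considered. As in [T], convergence is local in $t$, so trajectories may still break as $t\to\infty$. Finally, Mikhaylov [Mi] conjectures a value for the count on hyperbolic manifolds. Theorem C gives compactness there but does not compute the count.

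### f) Conventions

- $c_0$ is a constant larger than 1 that depends only on the metric and may grow from line to line. A constant $c_\epsilon$ may also depend on $\epsilon$.
- $\|\cdot\|$ is the $L^2$ norm on a slice $\{t\}\times Y$. An integral with no stated domain is over such a slice.
- $\nabla$ is the covariant derivative along $Y$, and a dot is $\nabla_t$. The gauge of Definition 1.1 is used throughout, so $E=\dot b$.
- $h=\langle a\otimes a\rangle=a^Ta$, and $\mathfrak t$ is the traceless part of $h$.
- $\gamma=\frac1{100}$.
- The norm on $\mathfrak{su}(2)$ is twice the one in [T].

### g) Sources

The identities in Section 2a are from [MW], [LT] and [T]. The use of $\mathfrak t$ and of the integral of $\langle a,B\rangle$ follows [T], and Lemma 2.2 reproves bounds of the kind found there. That paper bounds $\mathfrak{cs}$ from below by a multiple of $-K^{3/2}$. Theorem A gives the correct power and the correct coefficient.

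Lemma 4.3 adapts Stern's calculation [St]. The correction $1/|\nu|$ resembles the asymptotic form of the Atiyah-Hitchin metric; Habibi Esfahani and Li [EL] obtain $\mathbb Z/2$ harmonic 1-forms from Fueter sections with that target. Singular value thresholding is borrowed from convex optimization [CCS]. Lemma 4.2 is a tool for which no novelty is claimed; a related minimizing property is used in [LPZ]. Sun [Su] showed that small Seifert rational homology spheres have metrics with no $\mathbb Z/2$ harmonic 1-forms, which covers most of Lemma 4.6. Leung and Takahashi [LT] proved an energy bound on the round sphere.

## 2. Fundamental identities and first bounds

### a) Bochner-Weitzenböck identities

Any $\mathrm{ad}(P)$-valued 1-form $v$ of class $W^{1,2}$ on a slice obeys

$$\int\big(|\nabla v|^2+\mathrm{Ric}(v,v)+2\langle B,\operatorname{cof}v\rangle\big)=\|d_Av\|^2+\|d_A{*v}\|^2.\tag{2.1}$$

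Put $\mathfrak p(t)=\int\langle a,B\rangle$. Equations (1.1) and (2.1), with the Bianchi identity $\dot B=*d_AE$, give

$$\tfrac{d}{dt}\mathfrak{cs}=\|\dot a\|^2+\|E\|^2,\tag{2.2}$$

$$\tfrac{d}{dt}\mathfrak p=\|B\|^2+\tfrac12\int\big(|E|^2+|\nabla a|^2+\mathrm{Ric}(a,a)\big),\tag{2.3}$$

$$\tfrac12\tfrac{d^2}{dt^2}\|a\|^2=\|\dot a\|^2+\|\nabla a\|^2+2\|C\|^2+\int\mathrm{Ric}(a,a).\tag{2.4}$$

We have $B=\mathrm{Ric}-\frac12Rg+*d_\Gamma b+\operatorname{cof}b$, and the trace of $*d_\Gamma b$ is a divergence. Definition 1.1 therefore gives $\mathfrak p(t)=-\frac1{2t}\int R+O(t^{1/2})$. Integrating (2.3),

$$\mathfrak p(t_0)=-\frac1{2t_0}\int R+\int_0^{t_0}\!\!\int\Big(|B|^2+\tfrac12|E|^2+\tfrac12|\nabla a|^2+\tfrac12\langle\mathrm{Ric},h-t^{-2}g\rangle\Big)dt.\tag{2.5}$$

Finally, $a^TC=(\det a)\mathbb 1$, and so

$$|\dot{\mathfrak t}|\le2|a||B|.\tag{2.6}$$

### b) Paths with a pole

The next lemma is applied on each line $(0,2]\times\{x\}$ separately.

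**Lemma 2.1**: *Let $a$ be a smooth path of $3\times3$ matrices on $(0,2\ell]$ with $a-t^{-1}\mathbb 1\to0$ as $t\to0$. Define $B=\dot a+\operatorname{cof}a$, and put*

$$\mathcal E=\int_0^{2\ell}|B|^2dt,\qquad m=\ell^{-1}+|a(\ell)|+(\ell\mathcal E)^{1/2}.$$

*The following hold for $t\le\ell$, with a universal $c_0$:*

- $|\det a|\le c_0(t^{-3}+\mathcal E)$.
- $|a-t^{-1}\mathbb 1|\le c_0\,m\min(1,(mt)^{1/2})$.
- $|h-t^{-2}\mathbb 1|\le c_0(m^{3/2}t^{-1/2}+m^2)$. *Hence* $\int_0^\ell|h-t^{-2}\mathbb 1|\,dt\le c_0\ell m^2$.

***Proof of Lemma 2.1***: The third bullet follows from the second. The proof of the other two has two parts.

*Part 1*: Let $y=\det a-\frac12\int_0^t|B|^2$. The derivative of $\det a$ is $\langle C,B-C\rangle$, so

$$\dot y\le-\tfrac12|C|^2\le-\tfrac32|\det a|^{4/3}.$$

Thus $y$ is non-increasing, and $\dot y\le-c_0^{-1}|y|^{4/3}$ wherever $|y|>\mathcal E$. If $y(t)>\mathcal E$, integrate this over $(0,t]$ to get $y(t)\le c_0t^{-3}$. If $y(t)<-\mathcal E$, integrate it over $[t,2\ell]$ to get $|y(t)|\le c_0\ell^{-3}$. This proves the first bullet. It also gives $\int_t^\ell|C|^2\le c_0(t^{-3}+\mathcal E)$.

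The integral of $|\dot a|$ over $[t,\min(2t,\ell)]$ is therefore at most $c_0(t^{-1}+(t\mathcal E)^{1/2})$. A sum over dyadic intervals gives $|a|\le c_0(t^{-1}+m)$. This is the second bullet where $t\ge(c_0m)^{-1}$.

*Part 2*: Note that $\mathcal E\le m^3$. For $t\le1/m$, Part 1 and (2.6) give $|\mathfrak t|\le c_0m^{3/2}t^{-1/2}$. Write $a=f\mathbb 1+\sigma+w$, with $\sigma$ symmetric and traceless and $w$ skew. Then

$$\dot w=-fw+O(|\sigma||w|+|B|),\qquad \dot f=-f^2+O(|\sigma|^2+|w|^2+|B|),$$

and $\mathfrak t=2f\sigma+O(|\sigma|^2+|w|^2)$.

Fix a small universal $\delta$, and consider an interval $(0,t']\subset(0,1/m]$ on which $|ta-\mathbb 1|\le\delta$. On it, the equation for $w$ gives

$$|w|\le c_0\int_0^t|B|\le c_0m^{3/2}t^{1/2}.\tag{2.7}$$

The formula for $\mathfrak t$ gives the same final bound for $|\sigma|$. The equation for $f$ then gives $|f^{-1}-t|\le c_0m^{3/2}t^{5/2}$. So $|ta-\mathbb 1|\le c_0(mt)^{3/2}$ on $(0,t']$. By continuity, one may take $t'=(c_0m)^{-1}$. ∎

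### c) First bounds

**Lemma 2.2**: *There exists $\ell_0\in(0,\frac14]$, depending only on the metric, for which the following is true. Given a pole solution, put $M=1+\sup_{\ell_0\le t\le2}\|a(t)\|$. Then:*

- $\int_0^{3/4}(\|B\|^2+\|E\|^2+\|\nabla a\|^2)\,dt\le c_0M^2$.
- $\|a(t)\|\le c_0(M+t^{-1})$ *for all* $t\in(0,2]$.
- $\int_{\epsilon/2}^{1}(\|C\|^2+\|\nabla a\|^2)\,dt\le c_\epsilon M^2$ *for each* $\epsilon\in(0,1]$.

***Proof of Lemma 2.2***: Multiply (2.4) by a cut-off function supported in $[\frac14,2]$ and integrate. Since $B=\dot a+C$, this gives a time $t_1\in[\frac34,1]$ with $\|B(t_1)\|\le c_0M$. Hence $\mathfrak p(t_1)\le c_0M^2$.

Use (2.5) at $t_1$. By Lemma 2.1 with $\ell=\ell_0$, the curvature terms are at most

$$c_0\Big(\ell_0^{-1}+M^2+\ell_0^2\int_0^{2\ell_0}\|B\|^2dt\Big).$$

Fix $\ell_0$ so small that the last term can be absorbed. This proves the first bullet. It also gives $\|m\|\le c_0M$, so the second bullet follows from Lemma 2.1. The third follows from the second, using (2.4) and a cut-off function. ∎

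## 3. The function 𝔠𝔰 beyond the boundary layer

This section bounds $\mathfrak{cs}$ at a fixed time by an integral over a layer whose thickness is of order $1/M$.

**Proposition 3.1**: *Fix $\epsilon\in(0,\ell_0]$. Consider a pole solution and a number $L\ge1$ such that $t_0=L/M$ is at most $\epsilon/2$. Then*

$$\begin{aligned}\mathfrak{cs}(\epsilon)\ \ge\ &-\frac1{2t_0}\int R+\frac12\int_0^{t_0}\!\!\int\Big(|B|^2+|E|^2+|\nabla a|^2+\langle\mathrm{Ric},h-t^{-2}g\rangle\Big)dt\\&-c_0L^{-\gamma}M-c_\epsilon M^{1-\gamma/2}.\end{aligned}\tag{3.1}$$

*If also $t_0\le c_0^{-1}$, then*

$$\tfrac14\int_0^{t_0}\big(\|B\|^2+\|E\|^2+\|\nabla a\|^2\big)dt\le\mathfrak{cs}(\epsilon)+c_\epsilon LM.\tag{3.2}$$

The proof is in Section 3c. It applies (2.1) to a truncation of $a$, and it offsets the resulting curvature term with a truncation of $\det a$. Both truncations use the thresholds

$$s=10^3\,t^{-1-\gamma}|a|^{-\gamma},\qquad r=20s.$$

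Both vanish where $|a|\le s$, and in particular near $a=0$.

Any matrix can be written as $U\operatorname{diag}(\lambda_1,\lambda_2,\lambda_3)V$, with $U,V\in SO(3)$ and $\lambda_1\ge\lambda_2\ge|\lambda_3|$. The $\lambda_i$ are Lipschitz functions of the matrix. In the same frames, $C$ is diagonal with entries

$$(C_1,C_2,C_3)=(\lambda_2\lambda_3,\ \lambda_1\lambda_3,\ \lambda_1\lambda_2).$$

### a) The truncation of $a$

Let $\mathcal R_r(a)=(1-r/|a|)_+\,a$. Let $\mathcal S_r$ be the map that replaces each $\lambda_i$ by $\operatorname{sign}(\lambda_i)(|\lambda_i|-r)_+$. For fixed $r$, each of these maps is the identity minus the nearest point projection to a convex set. The sets are the radius $r$ balls for the Euclidean norm and for the operator norm. So both maps are 1-Lipschitz. Define

$$v=\mathcal S_r(\mathcal R_r(a)).$$

This is an $\mathrm{ad}(P)$-valued 1-form that is Lipschitz on each slice. It obeys $|a-v|\le3r$. For fixed $a$, it is a 3-Lipschitz function of $r$.

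**Lemma 3.2**: *For a solution to (1.1), $|\nabla v|^2\le|\nabla a|^2+|E|^2$ almost everywhere.*

***Proof of Lemma 3.2***: The skew part of $\nabla_ia_j$ is $\frac12\varepsilon_{ijk}E_k$, and its symmetric part is traceless. So for a unit vector $\xi$ we have $|\nabla_\xi a|\le\sqrt{2/3}\,|\nabla a|+\frac12|E|$. This gives the Kato inequality

$$|\nabla|a||^2\le\tfrac89|\nabla a|^2+|E|^2.\tag{3.3}$$

Only points where $\beta=r/|a|$ is less than 1 need be considered. There the differential of $\mathcal R_r$ fixes the radial direction and multiplies its orthogonal complement by $1-\beta$. Therefore

$$|D\mathcal R_r(\nabla a)|^2\le|\nabla a|^2-\beta\big(|\nabla a|^2-|\nabla|a||^2\big)\le|\nabla a|^2-\tfrac19\beta|\nabla a|^2+|E|^2.$$

Meanwhile $|\nabla v|\le|D\mathcal R_r(\nabla a)|+3|\nabla r|$ and $|\nabla r|\le\gamma\beta|\nabla a|$. Also $|D\mathcal R_r(\nabla a)|\le|\nabla a|$. On squaring, the terms with $\nabla r$ add at most $(6\gamma+9\gamma^2)\beta|\nabla a|^2$, which is at most $\frac19\beta|\nabla a|^2$. ∎

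### b) The truncation of $\det a$

Put $\varphi_\pm=\frac12(\lambda_2\pm\lambda_3)$. These lie in $[0,\lambda_2]$, and $\det a=\lambda_1(\varphi_+^2-\varphi_-^2)$. Let $p_\pm=(\varphi_\pm-s)_+$ and define

$$\psi=\lambda_1(p_+^2-p_-^2).$$

Since $|C|\le|a|^2$, this function obeys

$$|\psi-\det a|\le2\lambda_1\lambda_2s\le c_0t^{-1-\gamma}|C|^{1-\gamma/2}.\tag{3.4}$$

If $p_+$ or $p_-$ is non-zero, then $|a|>s$, and so $t|a|>200$. In particular, $\psi$ vanishes for small $t$ on any pole solution.

**Lemma 3.3**: *Let $a(t)$ be a smooth path of matrices, and put $B=\dot a+C$. Then, almost everywhere,*

$$\dot\psi\le\tfrac12|B|^2\qquad\text{and}\qquad\dot\psi\le|B|^2-\langle B,\operatorname{cof}v\rangle.$$

***Proof of Lemma 3.3***: The proof has three parts.

*Part 1*: The integrated forms of these inequalities are preserved under $C^1$ limits of paths. The matrices for which $a^Ta$ has a repeated eigenvalue form a set of codimension 2. So we may assume that $\lambda_1>\lambda_2>|\lambda_3|$ along the path. Then $\dot\lambda_i$ is the $i$-th diagonal entry of $\dot a$ in the frames $U,V$. In these frames, let $\eta$ be the diagonal matrix with entries

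$$(\eta_1,\eta_2,\eta_3)=\big(p_+^2-p_-^2,\ \ \lambda_1(p_+-p_-),\ \ \lambda_1(p_++p_-)\big).$$

Then

$$\dot\psi=\langle\eta,\dot a\rangle-2\eta_2\dot s.\tag{3.5}$$

The entries of $C$ are given by the same formula, with $\varphi_\pm$ in place of $p_\pm$. It follows that each $\eta_i$ lies between $0$ and $C_i$. It also follows that

$$\langle\eta,C\rangle\ge|\eta|^2,\qquad|\eta-C|\le3\lambda_1s.\tag{3.6}$$

If $\eta=0$, then $\dot\psi=0$. Moreover $\lambda_2\le2s$, so $\operatorname{cof}v=0$, and both inequalities hold. Assume from now on that $\eta\ne0$. Then $s<\lambda_2$ and $t|a|>200$. Since $|\dot a|\le|B|+|a|^2$ and $\lambda_1\le|a|\le\sqrt3\lambda_1$, differentiating $s$ gives

$$|\dot s|\le\gamma s\,\big(4\lambda_1+|B|/\lambda_1\big).\tag{3.7}$$

*Part 2*: We have $\langle\eta,C\rangle\ge\eta_3C_3\ge|\eta_2|\lambda_1s$. So (3.7) gives

$$2|\eta_2\dot s|\le8\gamma\langle\eta,C\rangle+2\gamma|\eta||B|.$$

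With (3.5) and (3.6), this yields

$$\dot\psi\le(1+2\gamma)|\eta||B|-(1-8\gamma)|\eta|^2\le\tfrac12|B|^2.$$

This proves the first inequality. It also proves the second where $\operatorname{cof}v=0$.

*Part 3*: Suppose that $\operatorname{cof}v\ne0$. Then $\lambda_2>r$, so $\lambda_1s\le\frac1{20}|C|$. Put $\zeta=C-\operatorname{cof}v$. This matrix is diagonal in the frames $U,V$. Each $\zeta_i$ lies between $0$ and $C_i$, and $\zeta_3\ge\lambda_1r$. Since $|C|\le\sqrt3\,C_3$,

$$\langle\zeta,C\rangle\ge|\zeta|^2,\qquad\langle\zeta,C\rangle\ge11\lambda_1s|C|.$$

Using $B=\dot a+C$, we get

$$|B|^2-\langle B,\operatorname{cof}v\rangle-\langle C,\dot a\rangle=|\dot a|^2+\langle\dot a,\zeta\rangle+\langle C,\zeta\rangle\ge\tfrac12|\dot a|^2+5\lambda_1s|C|.\tag{3.8}$$

On the other hand, $|\eta_2|\le|C|\le\sqrt3\lambda_1^2$. So (3.7) gives $2|\eta_2\dot s|\le\lambda_1s(|\dot a|+|C|)$. Then (3.5) and (3.6) give

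$$\dot\psi-\langle C,\dot a\rangle\le4\lambda_1s\,(|\dot a|+|C|)\le\tfrac12|\dot a|^2+5\lambda_1s|C|.$$

Comparison with (3.8) finishes the proof. ∎

### c) Proof of Proposition 3.1

Since $|a-v|\le3r$ and $|v|\le|a|$, we have $|\mathrm{Ric}(a,a)-\mathrm{Ric}(v,v)|\le c_0r|a|$. Combine (2.3), Lemma 3.2 and (2.1):

$$\tfrac d{dt}\mathfrak p\ \ge\ \|B\|^2+\tfrac12\int\big(|\nabla v|^2+\mathrm{Ric}(v,v)\big)-c_0\int r|a|\ \ge\ \int\big(|B|^2-\langle B,\operatorname{cof}v\rangle\big)-c_0\int r|a|.$$

The second inequality of Lemma 3.3 now gives

$$\frac d{dt}\Big(\mathfrak p-\int\psi\Big)\ge-c_0\,t^{-1-\gamma}\|a\|^{1-\gamma}.\tag{3.9}$$

Use Lemma 2.2 to choose $T\in[\epsilon/2,\epsilon]$ with $\|C(T)\|\le c_\epsilon M$. By the same lemma, $\|a\|\le c_0M$ on $[t_0,T]$. Integrate (3.9) over this interval. The right side contributes at least $-c_0t_0^{-\gamma}M^{1-\gamma}=-c_0L^{-\gamma}M$.

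At the upper end, (2.2) and (3.4) give

$$\mathfrak p(T)-\int\psi(T)\le\mathfrak{cs}(\epsilon)+c_\epsilon M^{1-\gamma/2}.$$

At the lower end, the first inequality of Lemma 3.3 gives $\int\psi(t_0)\le\frac12\int_0^{t_0}\|B\|^2dt$. Inserting (2.5) for $\mathfrak p(t_0)$ proves (3.1).

To get (3.2), use Lemma 2.1 with $\ell=t_0/2$. On $[t_0/2,t_0]$, use the bound $\|a\|\le c_0M$. The curvature terms in (3.1) are then at most

$$c_0\Big(LM+t_0^2\int_0^{t_0}\|B\|^2dt\Big)$$

in absolute value. The last term is absorbed when $t_0\le c_0^{-1}$. ∎

## 4. ℤ/2 harmonic 1-forms

### a) Two-valued forms of Sobolev class

For $w\in\mathcal W$, put $Q(w)=\int(|\nabla w|^2+\mathrm{Ric}(w,w))$.

**Lemma 4.1**: *Every $w\in\mathcal W$ obeys $Q(w)=\|dw\|^2+\|d{*w}\|^2$.*

***Proof of Lemma 4.1***: For smooth, single-valued $w$, the difference of the two integrands is the divergence of $J_i=w_j\nabla_jw_i-w_i\nabla_jw_j$. This vector field is even in $w$. We show that the same formula holds for its distributional divergence when $w\in\mathcal W$.

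Put $S=w\otimes w/|w|$. In a local orthonormal frame, $J_i$ is the sum of $\sum_j\theta_{ij}(\partial_jS)$ and a quadratic form in $w$ with smooth coefficients. Here $\theta_{ij}=w_j\,dw_i-w_i\,dw_j$ is a 1-form on the cone of possible values of $S$. Extend it to all symmetric matrices, keeping it skew in $i,j$, with coefficients that are homogeneous of degree 1 and smooth away from $0$.

For a smooth matrix-valued $S$, skew symmetry cancels the second derivatives in the divergence of $\sum_j\theta_{ij}(\partial_jS)$. The expression that remains is continuous from $W^{1,2}$ to $L^1$, because $\nabla S=0$ almost everywhere on $\{S=0\}$. Mollifying $S$ proves the claim. Now integrate over $Y$. ∎

**Lemma 4.2**: *If $\nu\in\mathcal W$ has $\|\nu\|=1$ and $Q(\nu)\le0$, then $\nu$ is a $\mathbb Z/2$ harmonic 1-form. It is Hölder continuous, with bounds that are locally uniform in the metric.*

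***Proof of Lemma 4.2***: By Lemma 4.1, $\nu$ minimizes $Q$ on $\mathcal W$, and $d\nu$ and $d{*\nu}$ vanish almost everywhere. The variations $(1+\delta\phi)\nu$, with $\phi$ a smooth function, give $\frac12\Delta|\nu|^2=|\nabla\nu|^2+\mathrm{Ric}(\nu,\nu)$ weakly. Hence $|\nu|\le c_0$.

Use normal coordinates and a radially parallel frame about a point. The pair $\pm\nu$ is then a 2-valued function in the sense of Almgren. Let $\mathcal D(\rho)$ be its Euclidean Dirichlet energy on the ball of radius $\rho$. For almost every $\rho$, let $w$ be a Dirichlet minimizing 2-valued function on that ball with the same boundary values. The average of the two values of $w$ is harmonic and vanishes on the boundary. So $w$ is also of the form $\pm w$. Radial truncation shows that $|w|\le c_0$. Since $\nu$ minimizes $Q$,

$$\mathcal D(\rho)\le(1+c_0\rho)\operatorname{Dir}(w)+c_0\rho^3.$$

Proposition 3.10 of [DS] says, in dimension 3, that $\operatorname{Dir}(w)$ is at most $\vartheta\rho$ times the energy of its boundary values, for a fixed $\vartheta<1$. So for small $\rho$, we have $\mathcal D\le\vartheta'\rho\,\mathcal D'+c_0\rho^3$ with $\vartheta'\in(\frac13,1)$. Therefore $\mathcal D(\rho)\le c_0\rho^{1/\vartheta'}$, and Morrey's lemma gives Hölder continuity.

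Near a point where $\nu\ne0$, a continuous choice of sign gives a closed and coclosed 1-form of class $W^{1,2}$. Such a form is smooth. ∎

### b) Two formulas for $\chi$

Let $\nu$ be a $\mathbb Z/2$ harmonic 1-form. On $Y-Z$, put $k=|\nu|$ and $e=\nu/k$. Write the second fundamental form of the leaves as $H\mathbb 1+II_0$, with $II_0$ traceless. Let $\mathcal K$ be the Gauss curvature of the leaves.

**Lemma 4.3**: *The integral in (1.3) is finite, the function $\mathcal Kk$ is integrable, and*

$$2\pi\chi(\nu)=\int_{Y-Z}\mathcal K\,k=\frac12\int_{Y-Z}\big(R-3\,\mathrm{Ric}(e,e)-2|II_0|^2-|\nabla_ee|^2\big)k.\tag{4.1}$$

***Proof of Lemma 4.3***: Since $\nu$ is closed and coclosed, $\nabla k=k(\nabla_ee-2He)$. This fact, the Gauss equation and the Bochner formula give:

- $|\nabla e|^2=2H^2+|II_0|^2+|\nabla_ee|^2$.
- $|\nabla\nu|^2=k^2(6H^2+|II_0|^2+2|\nabla_ee|^2)$, which is at most $3k^2|\nabla e|^2$.
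- $\mathcal K=\frac12R-\mathrm{Ric}(e,e)+H^2-\frac12|II_0|^2$.
- $\Delta k=k(|\nabla e|^2+\mathrm{Ric}(e,e))$.

Let $\phi$ be a smooth, non-decreasing function that is $0$ on $[0,1]$ and $1$ on $[2,\infty)$. For $\delta>0$,

$$\int\phi(k/\delta)\,\Delta k=-\delta^{-1}\int\phi'(k/\delta)\,|\nabla k|^2\le0.$$

So $k|\nabla e|^2$ is integrable, and therefore so are $|\nabla\nu|^2/k$ and $\mathcal Kk$. The middle expression is bounded by a multiple of the integral of $|\nabla\nu|^2/k$ over $\{\delta\le k\le2\delta\}$, which tends to $0$ with $\delta$. Hence $\int_{Y-Z}\Delta k=0$.

The four bullets give

$$\frac{|\nabla\nu|^2}{k}+Rk=2\mathcal Kk+2\Delta k=\big(R-3\,\mathrm{Ric}(e,e)-2|II_0|^2-|\nabla_ee|^2\big)k+3\Delta k.$$

Integrating proves (4.1). ∎

### c) Cases where $\chi$ is negative

**Lemma 4.4**: *If $Y$ is irreducible and atoroidal, and $\nu$ is of either type in Theorem B, then $\chi(\nu)<0$. For the first type, $-\chi(\nu)$ is at least the Thurston norm of the class of $\nu$.*

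***Proof of Lemma 4.4***: The proof has two parts.

*Part 1*: Let $\nu$ be an ordinary harmonic form with integer periods, so that $\nu=du$ for a map $u:Y\to\mathbb R/\mathbb Z$. By (4.1), the coarea formula and the Gauss-Bonnet theorem, $\chi(\nu)$ is the average Euler characteristic of the level sets of $u$. A component of a regular level set is not null-homologous, since $*\nu$ has non-zero integral over it. So it is not a sphere. Hence $\chi(\nu)\le-x(\nu)$, where $x$ is the Thurston norm.

This inequality extends to rational classes by scaling. It extends to real classes because $x$ is continuous and, by Fatou's lemma, (1.3) is lower semi-continuous. On an irreducible, atoroidal manifold, $x$ is positive on non-zero classes [Th].

*Part 2*: Let $\nu=\pm du$, where $u$ is an equivariant harmonic map to a tree $T$. Subdivide $T$ so that no edge is inverted. Two facts about $u$ are needed [GS]. It is a smooth harmonic function over the interior of each edge, and its distance to any point of $T$ is subharmonic.

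The map $u$ descends to a map from $Y$ to the graph $T/\pi_1(Y)$. We have $du=0$ almost everywhere over the vertices. So, as in Part 1, $\chi(\nu)$ is the integral over this graph of the Euler characteristics of the regular level sets. It is enough to show that no component $\Sigma$ of such a level set is a sphere or a torus.

A sphere in $Y$ bounds a ball. A torus in $Y$ is compressible, so it bounds a solid torus or lies in a ball. In each case $\Sigma$ bounds a compact region $V$ such that $\pi_1(\Sigma)$ and $\pi_1(V)$ have the same image in $\pi_1(Y)$. A component $\tilde V$ of the preimage of $V$ in the universal cover then has connected boundary. The map $u$ sends this boundary to a single point $z$, which the stabilizer of $\tilde V$ fixes. So $\operatorname{dist}(u,z)$ descends to a subharmonic function on $V$ that vanishes on $\Sigma$. It must be zero on $V$. This is impossible, as $du\ne0$ along $\Sigma$. ∎

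**Lemma 4.5**: *Hyperbolic metrics are admissible.*

***Proof of Lemma 4.5***: Here $R=3\,\mathrm{Ric}(e,e)$. If $\chi(\nu)\ge0$, then (4.1) forces $II_0=0$ and $\nabla_ee=0$ on $Y-Z$. Pass to the double cover of $Y-Z$ on which $e$ is single-valued. The flow lines of $e$ are geodesics, and along them $H'=1-H^2$ and $k'=-2Hk$. Thus $j=k^{-1/2}$ obeys $j''=j$.

It follows that $k$ does not reach $0$ in finite time, so the flow is complete. Since $j$ has a positive lower bound, it also follows that $k\to0$ along every flow line. But the flow preserves the finite measure $k\,d\mathrm{vol}$, because $d{*\nu}=0$. This contradicts the Poincaré recurrence theorem. ∎

**Lemma 4.6**: *Suppose that $Y$ is irreducible, atoroidal and Seifert fibered over $S^2$ with at most three exceptional fibers. Let $\xi$ generate the circle action. Then any invariant metric with $|\xi|=1$ is admissible.*

***Proof of Lemma 4.6***: Let $\nu$ be a $\mathbb Z/2$ harmonic 1-form, and put $f=\nu(\xi)$. On $Y-Z$ we have $df=\mathcal L_\xi\nu$. This is coclosed, since $\xi$ is a Killing field. So $f$ is locally harmonic on $Y-Z$. The function $|f|$ is continuous on $Y$ and vanishes on $Z$. By the maximum principle, it is constant.

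If $|f|>0$, then $Z$ is empty, and the choice of sign with $f>0$ makes $\nu$ an ordinary harmonic form. Lemma 4.4 then applies.

If $f=0$, then $\nu$ is invariant and descends to a two-valued form on the base orbifold, harmonic where it is non-zero. The square of its $(1,0)$ part is a continuous quadratic differential that is holomorphic where it is non-zero. By Radó's theorem, it is holomorphic in each orbifold chart. On the underlying sphere it has at most three poles, all simple. It therefore vanishes, which is a contradiction. ∎

## 5. The boundary layer

### a) The model solutions

For $\nu\in\mathbb R^3$ and $\tau>0$, put $k=|\nu|$ and $e=\nu/k$, and define

$$\lambda=k\coth k\tau,\qquad\mu=\frac{k}{\sinh k\tau},\qquad\Phi_\tau(\nu)=\mu\mathbb 1+(\lambda-\mu)\,e\otimes e.$$

Set $\Phi_\tau(0)=\tau^{-1}\mathbb 1$. The matrix $\Phi_\tau(\nu)$ is an even function of $\nu$, Lipschitz uniformly in $\tau$. It solves Nahm's equation $\partial_\tau\Phi=-\operatorname{cof}\Phi$, and $\Phi^T\Phi=\mu^2\mathbb 1+\nu\otimes\nu$.

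If $\beta\in\mathbb R^3$, then $[\beta,\Phi]$ denotes the matrix whose columns are the cross products of $\beta$ with those of $\Phi$. In this subsection, a dot is $\partial_\tau$.

**Lemma 5.1**: *There is a bounded function $\varepsilon\ge0$ on $(0,\infty)$, with limit $0$ at infinity, for which the following is true. Let $\nu,\xi\in\mathbb R^3$ with $\nu\ne0$, and let $\beta\in W^{1,2}([0,L];\mathbb R^3)$ with $\beta(0)=0$. Then*

$$\int_0^L\Big(|\dot\beta|^2+\big|D\Phi_\tau(\nu)\xi+[\beta,\Phi_\tau(\nu)]\big|^2\Big)d\tau\ \ge\ \Big(L-\frac{1+\varepsilon(L|\nu|)}{|\nu|}\Big)|\xi|^2.$$

***Proof of Lemma 5.1***: By scaling and rotation, assume that $\nu$ is the first coordinate vector. Then $\dot\lambda=-\mu^2$, $\dot\mu=-\lambda\mu$ and $\lambda^2=1+\mu^2$. Put

$$p=\lambda-\tau\mu^2,\qquad q=\mu(\tau\lambda-1),\qquad G=\tau-\lambda+2\tau\mu^2-\tau^2\lambda\mu^2.$$

Differentiation gives $\dot q=p\mu-q\lambda$ and $\dot G=p^2+2q^2$. Also $G(0)=0$.

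The diagonal entries of $D\Phi\,\xi+[\beta,\Phi]$ are $\xi_1(p,-q,-q)$. They contribute $G(L)\xi_1^2$ to the integral.

The entries in positions $(2,1)$ and $(1,2)$ are $(\lambda-\mu)\xi_2+\lambda\beta_3$ and $(\lambda-\mu)\xi_2-\mu\beta_3$. Write $\beta_3=\xi_2(\tau\mu-1)+u$, so that $u(0)=0$. These two entries and $\dot\beta_3$ contribute the integral of

$$(\xi_2q+\lambda u)^2+(\xi_2p-\mu u)^2+(\dot u-\xi_2q)^2=\xi_2^2\dot G-2\xi_2\,\partial_\tau(qu)+\dot u^2+(\lambda^2+\mu^2)u^2.$$

Since $\lambda\ge1$, the last two terms are at least $\partial_\tau(u^2)$. The integral is therefore at least $(G(L)-q(L)^2)\,\xi_2^2$. The same holds for $\xi_3$, using $\beta_2$.

Now take $\varepsilon(L)=|L-1-G(L)+q(L)^2|$. ∎

### b) The limit of the layer

For $\nu\in\mathcal W$ and $L\ge1$, put $\omega_L=\min\big(L,\ (1+\varepsilon(L|\nu|))/|\nu|\big)$, with $\omega_L=L$ where $\nu=0$.

**Proposition 5.2**: *Take a sequence as in Theorem A. There are a subsequence and $\nu\in\mathcal W$, with $\|\nu\|=1$, for which the first bullet of Theorem A holds. Moreover, for all $\epsilon\in(0,\ell_0]$ and $L\ge1$,*

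$$\liminf_{n\to\infty}\frac{\mathfrak{cs}_n(\epsilon)}{K_n}\ \ge\ \frac L2\,Q(\nu)-\frac12\int\Big(\omega_L|\nabla\nu|^2+R\,|\nu|\coth(L|\nu|)\Big)-c_0L^{-\gamma}.\tag{5.1}$$

***Proof of Proposition 5.2***: The proof has four parts. In it, constants may depend on the upper bound for $\mathfrak{cs}_n(2)/K_n$, except for the constant in (5.1).

*Part 1*: Let $M_n$ be the number from Lemma 2.2. It is at least $K_n$. For large $n$, (3.2) with $L=1$ gives $\mathfrak{cs}_n(\epsilon)\ge-c_\epsilon M_n$. By (2.2),

$$\|a_n(t)-a_n(1)\|\le c_\epsilon M_n^{1/2}\quad\text{for }t\in[\epsilon,2].\tag{5.2}$$

Taking $\epsilon=\ell_0$ shows that $M_n/K_n\to1$.

Use Lemma 2.2 to choose $t_n\in[\frac12,1]$ at which $\|\nabla a_n\|+\|C_n\|\le c_0M_n$. The tensors $S_n=M_n^{-1}h_n/|a_n|$ at time $t_n$ are bounded in $W^{1,2}(Y)$. Pass to a subsequence that converges in $L^2$, with limit $S\in W^{1,2}$. Then $M_n^{-2}h_n=S_n\operatorname{tr}S_n$ converges in $L^1$. The limit has rank at most 1, since $M_n^{-2}C_n\to0$. So $S=\nu\otimes\nu/|\nu|$ for some $\nu\in\mathcal W$. By (5.2), $\|\nu\|=1$, and the first bullet of Theorem A holds.

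*Part 2*: Fix $L$, and rescale by setting $\alpha_n(\tau)=M_n^{-1}a_n(\tau/M_n)$. For $\delta\in(0,\frac12)$ and large $n$, (2.6) and Lemma 2.2 give

$$\int\big|\mathfrak t_n(\delta)-\mathfrak t_n(L/M_n)\big|\le2\int_{L/M_n}^\delta\|a_n\|\,\|B_n\|\,dt\le c_0\delta^{1/2}M_n^2.$$

Let $n\to\infty$ and then $\delta\to0$. It follows that the traceless part of $\alpha_n^T\alpha_n$ at $\tau=L$ converges in $L^1(Y)$ to the traceless part of $\nu\otimes\nu$.

Apply Lemma 2.1 to $\alpha_n$ with $\ell=L$. This defines functions $\mathcal E_n$ and $m_n$ on $Y$. By Lemma 2.2, $\int\mathcal E_n\le c_0/M_n$, which tends to $0$. Every matrix obeys $|a|^2\le c_0(|\mathfrak t|+|\det a|^{2/3})$. With the first bullet of Lemma 2.1, this bounds $m_n^2$ by a sequence that converges in $L^1(Y)$. In particular, the functions $m_n^2$ are uniformly integrable.

*Part 3*: Any subsequence has a further subsequence along which the $L^1$ limits in Part 2 hold almost everywhere. Fix a point of $Y$ where they hold. The paths $\alpha_n$ at this point are bounded and equicontinuous on compact subsets of $(0,L]$. Any limit $\alpha$ solves Nahm's equation, and $\alpha-\tau^{-1}\mathbb 1\to0$ as $\tau\to0$.

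By (2.7) with $B=0$, the matrix $\alpha$ is symmetric for small $\tau$. By (2.6), $\alpha^2-\nu\otimes\nu$ is a multiple of the identity. So for small $\tau$, $\alpha=\mu\mathbb 1+(\lambda-\mu)e\otimes e$ for some functions with $\lambda^2-\mu^2=|\nu|^2$. Nahm's equation gives $\partial_\tau\lambda=|\nu|^2-\lambda^2$, and $\lambda$ has a pole at $0$. Hence $\alpha=\Phi_\tau(\nu)$.

The last two bullets of Lemma 2.1 and Vitali's theorem now give, on $(0,L)\times Y$,

$$\alpha_n-\Phi\to0\ \text{ in }L^2,\qquad\alpha_n^T\alpha_n-\Phi^T\Phi\to0\ \text{ in }L^1.\tag{5.3}$$

Since $\int_0^L(\mu^2-\tau^{-2})\,d\tau=L^{-1}-\lambda(L)$, the curvature terms in (3.1), divided by $M_n$, converge to

$$\frac12\int\big(L\,\mathrm{Ric}(\nu,\nu)-R\,|\nu|\coth(L|\nu|)\big).\tag{5.4}$$

*Part 4*: Put $\beta_n(\tau)=b_n(\tau/M_n)$, which vanishes at $\tau=0$. Then

$$\frac1{M_n}\int_0^{L/M_n}\big(\|E_n\|^2+\|\nabla a_n\|^2\big)dt=\int_0^L\!\!\int\big(|\partial_\tau\beta_n|^2+|\nabla^\Gamma\alpha_n+[\beta_n,\alpha_n]|^2\big)d\tau.\tag{5.5}$$

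By (3.2), this sequence is bounded. Pass to a subsequence that realizes its lower limit, and along which $\beta_n$ converges weakly in $L^2(Y;W^{1,2}[0,L])$. The limit $\beta$ vanishes at $\tau=0$. By (5.3), $\nabla^\Gamma\alpha_n+[\beta_n,\alpha_n]$ converges as a distribution to $D\Phi_\tau(\nu)\nabla\nu+[\beta,\Phi_\tau(\nu)]$. Being bounded in $L^2$, it converges weakly in $L^2$.

Now use weak lower semi-continuity. Apply Lemma 5.1 at almost every point where $\nu\ne0$, to each of the three directions $\xi=\nabla_i\nu$. This shows that the lower limit of (5.5) is at least $\int(L-\omega_L)|\nabla\nu|^2$. With (5.4) and (3.1), this proves (5.1). ∎

## 6. Proofs of Theorems A, B and C

### a) Proof of Theorem A

Take $\nu$ from Proposition 5.2. The left side of (5.1) has an upper bound that is independent of $L$. The ratio $\omega_L/L$ is at most 1, and it tends to $0$ wherever $\nu\ne0$. Also, $|\nu|\coth(L|\nu|)$ differs from $|\nu|$ by at most $1/L$. Divide (5.1) by $L$ and let $L\to\infty$. The result is $Q(\nu)\le0$. By Lemmas 4.1 and 4.2, $Q(\nu)=0$ and $\nu$ is a $\mathbb Z/2$ harmonic 1-form.

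Now let $L\to\infty$ in (5.1) itself. We have $\omega_L\le c_0/|\nu|$ and $\omega_L\to1/|\nu|$ on $Y-Z$. Lemma 4.3 permits the use of dominated convergence, and so

$$\liminf_{n\to\infty}\frac{\mathfrak{cs}_n(\epsilon)}{K_n}\ge-\frac12\int_{Y-Z}\Big(\frac{|\nabla\nu|^2}{|\nu|}+R|\nu|\Big)=-2\pi\chi(\nu).$$

Since $\mathfrak{cs}_n$ is non-decreasing and $\epsilon$ can be arbitrarily small, this holds at every $t\in(0,2]$. The last assertion of the theorem follows because $\mathfrak{cs}(2)\le\mathfrak{cs}_\infty$. ∎

### b) Proof of Theorem B

Combine Lemma 4.4 with Theorem A. ∎

### c) Proof of Theorem C

The proof has three parts.

*Part 1*: To prove openness, let $g_j\to g$ smoothly. Suppose that each $g_j$ has a $\mathbb Z/2$ harmonic 1-form $\nu_j$ with norm 1 and $\chi(\nu_j)\ge0$. By Lemmas 4.1 and 4.2, a subsequence converges uniformly, and weakly in $W^{1,2}$, to some $\nu\in\mathcal W$. The convergence is smooth away from the zeros of $\nu$, so $\nu$ is $\mathbb Z/2$ harmonic for $g$. In the last expression of (4.1), the curvature terms converge and the other terms are non-positive. Fatou's lemma gives $\chi(\nu)\ge0$. So $g$ is not admissible.

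A metric with positive Ricci curvature has no $\mathbb Z/2$ harmonic 1-forms, by Lemma 4.1. Hyperbolic metrics are admissible by Lemma 4.5. By geometrization and the classification of Seifert manifolds (see [AFW]), an irreducible, atoroidal $Y$ is either hyperbolic or Seifert fibered over $S^2$ with at most three exceptional fibers. So Lemmas 4.5 and 4.6 supply an admissible metric on every such $Y$.

*Part 2*: Fix an admissible metric. If the first bullet fails, there is a sequence with $K_n\to\infty$ and $\limsup\mathfrak{cs}_n(2)/K_n\le0$. Theorem A then gives a form with $\chi(\nu)\ge0$, which is a contradiction. The second bullet follows from the first and the theorem of Taubes quoted in Section 1a.

*Part 3*: On flat connections, $\mathfrak{cs}$ is a constant multiple of the imaginary part of the complex Chern-Simons invariant. This is locally constant on the variety of representations of $\pi_1(Y)$, which has finitely many components. So $\mathfrak{cs}_\infty$ is bounded on the solutions of the third bullet, and the second bullet applies to them.

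Their values of $K$ are bounded by the first bullet. Their values of $M$ are then bounded too, by the argument for (5.2). By (1.1),

$$\frac d{dt}\int\langle a,E\rangle=2\int\langle E,B\rangle,$$

and $\int\langle a,E\rangle\to0$ as $t\to\infty$. So for any $t_1>0$, the instanton number equals

$$\int_0^{t_1}\!\!\int\langle E,B\rangle\,dt-\frac12\int_{\{t_1\}\times Y}\langle a,E\rangle.$$

By Lemma 2.2, this is at most $c_0M^2$ in absolute value for a suitable $t_1\in[\frac12,\frac34]$. ∎
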